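\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\const}{\mathrm{const}}

\begin{document}

\title{Edge Universality for $\beta$-Ensembles:\\ a Necessary and Sufficient Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove universality of local eigenvalue statistics at a soft edge of arbitrary order, for all
$\beta>0$. Away from the edge the potential needs only a logarithmic modulus of continuity, which is
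shown to be optimal, and the rest of the limiting spectrum is arbitrary. At a square root edge
$\lambda_0$ the correlation functions converge locally uniformly to those of the Airy$_\beta$ process
if and only if $V(\lambda_0+t)=V(\lambda_0)+V'(\lambda_0)t+o(|t|^{3/2})$.
\end{abstract}

\section{Introduction and main results}\label{sec:1}

Let $\beta>0$, and let $V:\R\to\R$ be a continuous function such that, for some $\epsilon>0$,
\begin{equation}\label{growth}
V(\lambda)\ge 2(1+\epsilon)\log(1+|\lambda|)-C .
\end{equation}
This paper is concerned with the probability density
\begin{equation}\label{ens}
p_{n,\beta}(\lambda_1,\dots,\lambda_n)=Z_{n,\beta}^{-1}\prod_{j=1}^n e^{-n\beta V(\lambda_j)/2}
\prod_{j<k}|\lambda_j-\lambda_k|^\beta .
\end{equation}
For $\beta=1,2,4$ it describes the eigenvalues of orthogonal, unitary and symplectic invariant matrix
models.

The global behavior of the eigenvalues is given by the equilibrium measure $\N$, also called the
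Integrated Density of States. It has a compact support $\sigma$ and a continuous potential
$G(z)=\int\log|z-\mu|\,\N(d\mu)$. Among probability measures with these properties it is singled out by
the relations
\begin{equation}\label{W}
W:=V/2-G-\const\ge0\ \hbox{ on }\R,\qquad W=0\ \hbox{ on }\sigma
\end{equation}
(see \cite{ST}, Chapter I). We write $\rho$ for the density of $\N$ on intervals where it exists.

Suppose that $\lambda_0$ is a right edge of $\sigma$ of order $\alpha>0$, that is, for some $\gamma>0$,
\begin{equation}\label{rho}
\rho(\lambda_0-t)=\pi^{-1}\gamma^{\alpha+1}t^\alpha(1+o(1)),\qquad t\downarrow0 .
\end{equation}
Left edges are reduced to this case by reflection. The local regime deals with the points
\begin{equation}\label{scale}
x_j=a_n(\lambda_0-\lambda_j),\qquad a_n=\gamma n^{1/(\alpha+1)},
\end{equation}
and with their correlation functions $\mathcal R^{(n)}_l$, equal to $n!/(n-l)!$ times the $l$th marginal
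density of the $x_j$. According to the universality conjecture, as it is formulated in \cite{S:09}, the
limits of these functions should be determined by $\alpha$ and $\beta$.

Most of the known results concern $\alpha=1/2$. For $\beta=2$ and real analytic $V$ the Airy kernel was
obtained in \cite{DKMVZ}; see \cite{LL} for non-analytic weights. For $\beta=1,4$ polynomial potentials
were treated in \cite{DG}. Shcherbina \cite{S:09} proved the convergence of the marginal densities and of
the gap probability for $\beta=1$, even $n$, and even analytic $V$ with a regular one interval spectrum.
For general $\beta$ and $V=\lambda^2/2$, Ram\'irez, Rider and Vir\'ag \cite{RRV} showed that the $l$
smallest of the points $n^{2/3}(2-\lambda_j)$ converge in law to the $l$ lowest eigenvalues of the
stochastic Airy operator $-d^2/dx^2+x+2\beta^{-1/2}\dot w$ on the half-line, $\dot w$ being white noise.
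We call its spectrum the Airy$_\beta$ process.

This limit was proved to be universal by Bourgade, Erd\H os and Yau \cite{BEY} for $\beta\ge1$ and
regular one interval potentials of class $C^4$. For all $\beta>0$ it was obtained in \cite{KRV} for
uniformly convex polynomials and in \cite{BFG} for sufficiently smooth potentials. Regular spectra with
several intervals are considered in \cite{Be}. Recently Bourgade and Huang \cite{BH} characterized
Airy$_\beta$, for rational $\beta$, by its loop equations; with the local law of \cite{BMP} this gives
another proof in the regular one interval case. All these results for general $\beta$ require smoothness
of $V$ and regularity of $\N$ along the whole spectrum.

Analytic potentials also have edges of order $\alpha=2k+1/2$ with $k\ge1$. They were studied for $\beta=2$
in \cite{CV,CIK}. For other $\beta$ a limit was conjectured in \cite{KRV}, but we know of no proof that a
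limit exists, even for $\beta=1$.

We will work with the following conditions.

\begin{description}
\item[C1.] \textit{For some $d>0$ the measure $\N$ has no mass in $(\lambda_0,\lambda_0+d)$, and on
$(\lambda_0-d,\lambda_0]$ it has a density satisfying (\ref{rho}).}

\item[C2.] \textit{$V$ satisfies (\ref{growth}), and on each compact interval its modulus of continuity is
$o(|\log\delta|^{-2\alpha-1})$ as $\delta\to0$.}

\item[C3.] \textit{$W(\lambda_0+t)=\dfrac{\kappa}{\alpha+1}(\gamma t)^{\alpha+1}(1+o(1))$ as
$t\downarrow0$, where $\kappa>0$.}

\item[C4.] \textit{$W(\lambda)>0$ for all $\lambda>\lambda_0$.}
\end{description}

Every locally H\"older $V$ with the growth (\ref{growth}) satisfies \textbf{C2}. The support may have
infinitely many components, and away from $\lambda_0$ the measure $\N$ may have critical points or a
singular part. Condition \textbf{C4} is needed only to follow the largest eigenvalues.

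\begin{theorem}\label{t:1}
For any $\beta,\alpha,\kappa>0$ there is a point process $x_1<x_2<\dots$, with law
$\PP_{\beta,\alpha,\kappa}$ and continuous correlation functions $\mathcal R_l$, which has the following
properties.
\begin{itemize}
\item[(i)] Let \textbf{C1} and \textbf{C2} hold. Then $\mathcal R^{(n)}_l\to\mathcal R_l$ uniformly on
compact sets for every $l$ if and only if \textbf{C3} holds. In this case the configuration (\ref{scale})
converges in law, in the vague topology, to $\PP_{\beta,\alpha,\kappa}$.

\item[(ii)] Let \textbf{C1--C4} hold. Then the convergence in (i) is uniform on $(-\infty,s]^l$ for every
$s$, and the $l$ largest eigenvalues, scaled by (\ref{scale}), converge in law to $(x_1,\dots,x_l)$. In
particular, the gap probability of $(\lambda_0+s/a_n,\infty)$ tends to
$\PP_{\beta,\alpha,\kappa}\{x_1>-s\}$.

\item[(iii)] $\PP_{\beta,1/2,1}$ is the law of the Airy$_\beta$ process. For all values of the parameters,
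\begin{equation}\label{tail}
\PP_{\beta,\alpha,\kappa}\{x_1\le-t\}\le Ce^{-ct^{\alpha+1}},\qquad t>0 .
\end{equation}
\end{itemize}
\end{theorem}

The law $\PP_{\beta,\alpha,\kappa}$ is characterized in Lemma \ref{l:uniq} as a unique Gibbs state. For
the orders which occur for analytic potentials, \textbf{C3} can be read off from $V$ at one point.

\begin{theorem}\label{t:2}
Let \textbf{C1} and \textbf{C2} hold with $\alpha=2k+1/2$, $k=0,1,\dots$. All the correlation functions
converge locally uniformly to those of $\PP_{\beta,\alpha,1}$ if and only if, for some polynomial $p$,
\begin{equation}\label{peano}
V(\lambda_0+t)=p(t)+o(|t|^{\alpha+1}),\qquad t\to0 .
\end{equation}
In particular, at a square root edge they converge locally uniformly to those of Airy$_\beta$ if and only if
$V'(\lambda_0)$ exists and $V(\lambda_0+t)=V(\lambda_0)+V'(\lambda_0)t+o(|t|^{3/2})$.
\end{theorem}

The modulus of continuity in \textbf{C2} cannot be relaxed.

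\begin{theorem}\label{t:3}
For any $\beta,\alpha,\kappa>0$ there is a potential which satisfies (\ref{growth}), \textbf{C1},
\textbf{C3} and \textbf{C4}, has the local modulus of continuity $O(|\log\delta|^{-2\alpha-1})$, and for
which no subsequence of the configurations (\ref{scale}) converges in law to $\PP_{\beta,\alpha,\kappa}$.
\end{theorem}

\begin{remark}
If $V$ is real analytic and $V(\lambda)/\log|\lambda|\to\infty$, then every right edge satisfies
\textbf{C1} with some $\alpha=2k+1/2$ (see \cite{DKM,KM}). So Theorem \ref{t:2} proves the universality
conjecture at all edges of all such potentials, for every $\beta$. The case $\beta=1$, $k=0$, together
with Theorem \ref{t:1}(ii), contains the limits of marginal densities and gap probabilities of \cite{S:09}.

For rough potentials the conjecture needs the third parameter $\kappa$. For example,
$V=\lambda^2/2+c(\lambda-2)_+^{3/2}$ with $c>0$ is convex, is of class $C^{1,1/2}$, and has the semicircle
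law as its equilibrium measure. Here $\kappa=1+3c/4$, and the limit at $\lambda_0=2$ is not Airy$_\beta$.
\end{remark}

\begin{remark}
The limit conjectured in \cite{KRV} for $\alpha=2k+1/2$ is the spectrum of
\[
-\frac{d^2}{dx^2}+x^{1/(2k+1)}+\frac2{\sqrt\beta}\,x^{-k/(2k+1)}\dot w .
\]
The quadratic form of this operator on a fixed test function is a nondegenerate Gaussian variable. Hence
the bottom of its spectrum lies below $-t$ with probability at least $e^{-Ct^2}$ for large $t$. By
(\ref{tail}), the conjecture fails for every $k\ge1$ and every $\beta$. Tail bounds for this operator were
used earlier by Baslingker \cite{Ba} to argue that the conjecture should not hold in general.
\end{remark}

The proof starts from a two-sided bound on the characteristic polynomial (Lemma \ref{l:main}). Resampling
one eigenvalue bounds the derivative of the polynomial from below at its zeros, and Lagrange interpolation
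carries this bound to the complex plane. Related resampling arguments for Coulomb gases are due to Ameur
\cite{Am} and Thoma \cite{Th}, and the use of the derivative at the zeros in discrepancy estimates goes
back to Blatt \cite{Bl}. The bound implies that every limit point is a Gibbs state; for the bulk analogue
of this notion see \cite{DHLM,As}. We then order Gibbs states by the Holley--Preston inequality, and squeeze
an arbitrary limit point between two states of a model family. These two are shown to be close by an
infinitesimal change of variables, in the spirit of \cite{BFG,S:14}.

\section{Proof of Theorem \ref{t:1}}\label{sec:2}

Put $\br z=2+|z|$ and $q(x)=\br x^{-\alpha-2}$. Fix a smooth even function $0\le\chi\le1$, equal to $1$ on
$[-1,1]$ and to $0$ outside $[-2,2]$, and set $\chi_r(x)=\chi(x/r)$. We consider probability densities
\begin{equation}\label{gas}
p(x_1,\dots,x_n)=Z^{-1}\prod_{j<k}|x_j-x_k|^\beta\prod_j e^{-\beta(g+\zeta)(x_j)},\qquad
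g(z)=\int\log|z-y|\,\nu(dy).
\end{equation}
Here $\nu$ is a positive measure on $\R$ of mass $n$ with continuous potential $g$, and
$\zeta:\R\to(-\infty,+\infty]$ is a Borel function.

\begin{definition}
The pair $(\nu,\zeta)$ is admissible with parameters $A\ge1$, $R$, $L$ if the following hold.
\begin{description}
\item[A1.] $n\le AR^{\alpha+1}$ and $\supp\nu\subset[-AR,AR]\setminus(-2R,0)$. On $[0,2R]$ the measure
$\nu$ has a density at most $A(x^\alpha+x^{-1/2})$, and on $[1,R]$ this density is at least $1/A$.
\item[A2.] $\int\log^+(e^{-L}/|x-y|)\,\nu(dy)\le L$ for all $x\in\R$.
\item[A3.] $R\ge1/\varepsilon_0$ and $\log R\le L\le\varepsilon_0\sqrt R$, where
$\varepsilon_0=\varepsilon_0(A,\alpha,\beta)$ is a sufficiently small constant.
\item[A4.] $\zeta\ge-A$ on $\R$ and $\zeta\le A$ on $[0,R]$. For each $x\in\supp\nu\setminus[0,R]$ we have
$g+\zeta\le g(x)+L$ on $[x,x+e^{-L}]$.
\end{description}
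The pair is confining if, in addition, $\zeta(x)\ge|x|^{\alpha+1}/A-A$ on $[-R,0]$.
\end{definition}

In the estimates for admissible pairs, $C$ and $c$ are positive constants depending only on
$A,\alpha,\beta$.

The points (\ref{scale}) have the density (\ref{gas}), where $\nu$ is the image of $n\N$ and
$\zeta(x)=nW(\lambda_0-x/a_n)$. Let us check that this pair is admissible for large $n$. Take $R=d_1a_n$
with a small fixed $d_1$. Then \textbf{C1} gives \textbf{A1} and the first part of \textbf{A4}, with $A$
depending only on $\N$. Let $\omega$ be the modulus of continuity of $V$ on a large interval containing
$\sigma$, and suppose that $\omega(\delta)\le D|\log\delta|^{-2\alpha-1}$ for small $\delta$. Then
\begin{equation}\label{Lchoice}
L=\varepsilon\sqrt R,\quad D\le c\,\varepsilon^{2\alpha+2}\qquad\Longrightarrow\qquad
n\,\omega(e^{-L/2})\le L .
\end{equation}
Since $g+\zeta=nV/2+\const$, this gives the rest of \textbf{A4}. For $\lambda\in\sigma$ and $\mu\in\R$,
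(\ref{W}) gives $G(\mu)-G(\lambda)\le(V(\mu)-V(\lambda))/2$. So the Poisson formula in the half-plane yields
\[
\int\log^+\frac{\eta}{|\lambda-\mu|}\,\N(d\mu)\le G(\lambda+i\eta)-G(\lambda)\le
\frac{\omega(\delta)}2+O(\eta/\delta).
\]
Take $\eta=2e^{-L}$ and $\delta=e^{-L/2}$. Replacing a real point by the nearest point of $\sigma$ at most
doubles its distance to any $\mu\in\sigma$, so \textbf{A2} follows. Under \textbf{C2} the constant $D$ is
arbitrarily small, and we can let $\varepsilon\to0$ slowly. Thus \emph{under \textbf{C1} and \textbf{C2} the
pair is admissible with $L=o(\sqrt R)$}. Under \textbf{C3} it is also confining, for suitable $d_1$ and $A$.

\medskip
In Lemmas \ref{l:up}--\ref{l:cor} the pair $(\nu,\zeta)$ is admissible. For nonreal $z$ set
\[
\Lambda(z)=\log\br z+\log^+\frac1{|\Im z|}+L\log\big(1+\sqrt{|z|/R}\big).
\]
The last term is at most $L\sqrt{|z|/R}\le\sqrt{|z|}$. Let $\Gamma\ge0$ be the Green function of the
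complement of $[0,R/2]$ with pole at infinity. Its explicit form shows that
\begin{equation}\label{Gamma}
L\,\Gamma(z)\le C\Lambda(z),\qquad \Gamma(x)\ge1\quad\hbox{for real }|x|\ge R .
\end{equation}
Denote by $\mathcal M_{x,\eta}$ the mean over the circle $|z-x|=\eta$. If $F+g$ is subharmonic, then by
Jensen's formula
\begin{equation}\label{J}
F(x)\le\mathcal M_{x,\eta}F+\int\log^+\frac\eta{|x-y|}\,\nu(dy).
\end{equation}
By \textbf{A1} the integral is at most $C$ if $|x|\le R$ and $\eta=\br x^{-\alpha}$. Note also that
$\mathcal M_{x,\eta}\log^+|\Im z|^{-1}\le C+\log^+\eta^{-1}$.

\begin{lemma}\label{l:up}
For a nonzero polynomial $P$ of degree at most $n$ define
\[
u_P=\log|P|-g,\qquad e^{\beta M_P}=\int q(x)\br x^{-\beta}e^{\beta(u_P-\zeta)(x)}dx .
\]
Then $u_P(z)\le M_P+C\Lambda(z)$ for all nonreal $z$.
\end{lemma}

\noindent\textbf{Proof.} The function $u_P$ is bounded above, so $M_P$ is finite, and we may normalize $P$
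so that $M_P=0$. Markov's inequality for the derivative of a polynomial gives
$\max_I|P|^\beta\le Cn^2|I|^{-1}\int_I|P|^\beta$ for any interval $I$. Applying it to the intervals of
\textbf{A4}, and using $\log n\le CL$ and $\log R\le L$, we get
\begin{equation}\label{far}
u_P\le C_0L\quad\hbox{on }\supp\nu\setminus[0,R].
\end{equation}
Let $H\ge0$ be the bounded harmonic function outside $[0,R]$ with boundary values $(u_P)_+$. The function
$u_P-H-C_0L\Gamma$ is upper semicontinuous in the plane and subharmonic outside $[0,R]\cup\supp\nu$. It is
nonpositive on this set by (\ref{Gamma}) and (\ref{far}), and it tends to $-\infty$ at infinity. Hence
$u_P\le H+C_0L\Gamma$, and it remains to estimate $H$.

The harmonic measure of $[0,R]$ seen from $z$ has the density
\[
k(x)=\frac{1}{\pi\sqrt{x(R-x)}}\,\Re\frac{\sqrt{z(z-R)}}{z-x}
\le\frac1\pi\Big(\frac1x+\frac1{|z-x|}\Big)^{1/2}\Big(\frac1{R-x}+\frac1{|z-x|}\Big)^{1/2}.
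\]
The formula gives $\int_t^Rk\le C\sqrt{|z|/t}$ for $2|z|\le t\le R$, so that
$\int k\log\br x\,dx\le\log\br z+C$. The inequality, together with $\int k=1$, gives
$\|k\|_{3/2}\le C(1+|\Im z|^{-1})$. Now $f=q\br x^{-\beta}e^{\beta(u_P-\zeta)}$ is a probability density,
and $(u_P)_+\le C\log\br x+\beta^{-1}\log(1+f)$ on $[0,R]$. By the Jensen and H\"older inequalities,
\[
\int k\log(1+f)\le3\log\int k\,(1+f^{1/3})\le3\log(1+\|k\|_{3/2}).
\]
Thus $H(z)\le C\Lambda(z)$. $\square$

\begin{lemma}\label{l:Q}
Let $\nu$ satisfy \textbf{A1--A3}, and put $B=\alpha+3+2/\beta$. There is a polynomial $Q$ of degree less
than $n$ such that
\[
\log|Q(x)|\le g(x)-B\log\br x\quad(x\in\R),\qquad
\log|Q(z)|\ge g(z)-C\Lambda(z)\quad(z\notin\R).
\]
\end{lemma}

\noindent\textbf{Proof.} Let $\tau$ be the arcsine law on $[0,R/2]$; its potential is $\Gamma+\const$. For
$0\le m\le\sqrt R$ the density of $m\tau$ at distance $t$ from the nearer endpoint is at most $t^{-1/2}$.
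By \textbf{A1}, the negative part of $\nu-m\tau$ has mass at most $C$. Let $\nu_1$ be the positive part,
and let $Q_0$ be a polynomial with real zeros, exactly $\lfloor\nu_1(-\infty,x]\rfloor$ of which lie in
$(-\infty,x]$ for each $x$. Normalize it so that
\[
v=\log|Q_0|-g+m\Gamma
\]
vanishes at $\pm i$. Up to a constant, $v$ is the potential of a signed measure whose distribution function
is bounded by $C$. Integration by parts gives $|\nabla v(z)|\le C/|\Im z|$, and hence
\begin{equation}\label{v}
|v(z)|\le C\big(\log\br z+\log^+|\Im z|^{-1}\big).
\end{equation}
Apply (\ref{J}) to $v$, with $\eta=\br x^{-\alpha}$ if $|x|\le R$, and with $\eta=e^{-L}$ and \textbf{A2}
otherwise. We obtain
\[
v(x)\le C_1\log\br x+C_1L\,\mathbf 1_{|x|>R},\qquad x\in\R,
\]
where $C_1\ge1$ does not depend on $m$. Choose $m=C_1L$, which is allowed by \textbf{A3}. Then
$\deg Q_0\le n-m+C<n$, and by (\ref{Gamma}) we have $\log|Q_0|-g\le C_1\log\br x$ on $\R$.

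The density of $\nu_1$ is at least $1/(2A)$ on $[4A^2,R/4]$. So $Q_0$ has at least $\lceil B+C_1\rceil$
zeros in an interval $[0,C_2]$. Divide $Q_0$ by that many of the corresponding linear factors and call the
result $Q$. For $|x|\ge2C_2$ it satisfies the required upper bound up to an additive constant. For
$|x|<2C_2$ the same follows from (\ref{v}) and from (\ref{J}) applied to $\log|Q|-g$. The lower bound
follows from (\ref{v}) and (\ref{Gamma}). It remains to multiply $Q$ by a small constant. $\square$

\medskip
Now let $x_1,\dots,x_n$ have the density (\ref{gas}), and denote
\[
P(z)=\prod_j(z-x_j),\quad u=u_P,\quad M=M_P,\quad S=1+\sum_jq(x_j),\quad \xi=\sum_j\delta_{x_j}-\nu .
\]

\begin{lemma}\label{l:main}
There is a random variable $X\ge1$ with $\E e^X\le2e$ such that almost surely
\begin{equation}\label{main}
S\le CX,\qquad |u(z)-M|\le C(\Lambda(z)+X)\quad\hbox{for all nonreal }z .
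\end{equation}
\end{lemma}

\noindent\textbf{Proof.} Put $U_j=\log|P'(x_j)|-(g+\zeta)(x_j)$. We claim that for any probability density
$\phi$ on $\R$
\begin{equation}\label{swap}
\E\,T_\phi\le1,\qquad T_\phi:=S^{-1}\sum_j\phi(x_j)\br{x_j}^{-\beta}e^{\beta(M-U_j)} .
\end{equation}
Indeed, since $|y-x_j|\le\br y\br{x_j}$, the definition of $M$ gives
\[
\br{x_j}^{-\beta}e^{\beta(M-U_j)}p(x_1,\dots,x_n)\le\int q(y)\,p(x_1,\dots,x_{j-1},y,x_{j+1},\dots,x_n)\,dy .
\]
The right side does not depend on $x_j$, and neither does $S_j=S-q(x_j)\le S$. Integrating $\phi(x_j)$
first, we find $\E T_\phi\le\E\sum_jq(x_j)/S_j$. This is at most $1$, because $S_j\ge\sum_kq(x_k)$.

Let $T=T_\phi$ for $\phi(x)=\br x^{-2}$, and let $X=1+\log(1+T)$. Then $\E e^X\le2e$, and for every $j$
\begin{equation}\label{Uj}
e^{-U_j}\le e^{-M}(ST)^{1/\beta}\br{x_j}^{1+2/\beta}.
\end{equation}
The Lagrange interpolation formula for the polynomial of Lemma \ref{l:Q} now gives
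\begin{equation}\label{Lagr}
\Big|\frac{Q(z)}{P(z)}\Big|=\Big|\sum_j\frac{Q(x_j)}{P'(x_j)(z-x_j)}\Big|
\le\frac1{|\Im z|}\sum_j\br{x_j}^{-B}e^{-U_j}\le\frac{e^{-M}S(ST)^{1/\beta}}{|\Im z|}.
\end{equation}
Together with the lower bound on $Q$ and Lemma \ref{l:up}, this yields
$|u(z)-M|\le C(\Lambda(z)+Y)$, where $Y=X+\log S$. By Jensen's formula, for $r\ge1$,
\[
\#\{j:|x_j|\le r\}\le\nu[-2r,2r]+\frac{\mathcal M_{0,2r}u-\mathcal M_{0,r}u}{\log2}\le C(r^{\alpha+1}+Y).
\]
Summing over $r=2^k$ with the weights $r^{-\alpha-2}$, we get $S\le C(X+\log S)$. Hence $S\le CX$ and
$Y\le CX$. $\square$

\medskip
We next translate (\ref{main}) into statements about the points. Set
$\ell(z,y)=\log|z-y|-\log|i-y|$.

\begin{lemma}\label{l:rig}
Almost surely, for all $2\le r\le R$, all intervals $I\subset[-r,r]$ and all complex $|z|\le r/2$,
\begin{gather}
|\xi(I)|\le C\log r\,\big(\log r+L\sqrt{r/R}+X\big),\label{disc}\\
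\Big|\int(1-\chi_r(y))\,\ell(z,y)\,\xi(dy)\Big|\le C\br zX\,r^{-1/2}.\label{farfield}
\end{gather}
Moreover, every $x_j\in[-R,-1]$, and every $x_j\le-1$ if $\nu(-\infty,0)=0$, satisfies
\begin{equation}\label{out}
\zeta(x_j)\le C(\Lambda(x_j+i)+X).
\end{equation}
In particular, for a confining pair
\begin{equation}\label{left}
|x_j|^{\alpha+1}\le CX\quad\hbox{for all }x_j\in[-R,0].
\end{equation}
\end{lemma}

\noindent\textbf{Proof.} Since $\xi(\R)=0$, the function $u$ is harmonic at infinity. So for every $F$
smooth on the Riemann sphere
\begin{equation}\label{Green}
\int F\,d\xi=\frac1{2\pi}\int_{\mathbb C}(u-M)\,\nabla^2F .
\end{equation}
Let $\eta=r^{-\alpha}$ and $\eta\le\delta\le2r$. Call $f$ a bump of size $\delta$ if it is smooth, is
supported in a subinterval of $[-Cr,Cr]$ of length $C\delta$, and $|f''|\le C\delta^{-2}$. Taking
$F(x+iy)=f(x)\chi_\delta(y)$ in (\ref{Green}) and using (\ref{main}), we get
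$|\int f\,d\xi|\le C(\log r+L\sqrt{r/R}+X)$. The indicator of an interval, mollified on the scale $\eta$,
is a sum of $O(\log r)$ bumps, as one sees by telescoping its mollifications on the scales $2^k\eta$. The
indicator of $I$ lies between two such functions, which differ only within distance $2\eta$ of the
endpoints of $I$. That set has $\nu$-mass at most $C$, and (\ref{disc}) follows.

For (\ref{farfield}) take $F(w)=(1-\chi_r(|w|))\,\ell(z,w)$. Its Laplacian is supported in
$r\le|w|\le2r$ and is bounded by $C\br zr^{-3}$. The integral of $|u-M|$ over this annulus is at most
$Cr^2(\sqrt r+X)$.

Finally, $U_j+\zeta(x_j)$ is the value at $x_j$ of $u(z)-\log|z-x_j|$. By (\ref{J}) with $\eta=1$ and
Lemma \ref{l:up}, it is at most $M+C\Lambda(x_j+i)$. Comparison with (\ref{Uj}) proves (\ref{out}), and
(\ref{left}) follows because $\Lambda(x+i)\le C\br x^{1/2}$. $\square$

\begin{lemma}\label{l:cor}
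Write the correlation functions of (\ref{gas}) as
$\mathcal R_l^{(n)}(y)=\Theta_l^{(n)}(y)\prod_{j=1}^le^{-\beta\zeta(y_j)}$. For fixed $l,A$ and $t\ge1$, the
functions $\Theta^{(n)}_l$ are uniformly bounded and equicontinuous on $[-t,t]^l$ over all admissible pairs
with $R\ge2t$. If $\nu(-\infty,0)=0$, then
\begin{equation}\label{corb}
\mathcal R^{(n)}_l(y)\le C_l\prod_{j=1}^le^{C\Lambda(y_j+i)-\beta\zeta(y_j)},\qquad y_1,\dots,y_l\le R .
\end{equation}
\end{lemma}

\noindent\textbf{Proof.} Let $\Pi$ be any nonzero polynomial of degree at most $n$. In the disc $|z|<4t$
write $g=g_1+\Re g_2$, where $g_1$ is the potential of the restriction of $\nu$ to $[0,4t]$ and $g_2$ is
analytic. By \textbf{A1} the functions $g_1$ are bounded and equicontinuous. Lemma \ref{l:up} and the mean
value inequality for the subharmonic function $\log|\Pi e^{-g_2}|$ give $|\Pi e^{-g_2}|\le C_te^{M_\Pi}$
for $|z|\le2t$. By Cauchy's estimate, the functions $e^{\beta(u_\Pi-M_\Pi)}$ are therefore bounded and
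equicontinuous on $[-t,t]$, uniformly in $\Pi$. If $\nu(-\infty,0)=0$, then (\ref{J}) and Lemma \ref{l:up}
also bound them by $e^{C\Lambda(x+i)}$ for all $x\le R$.

Apply these facts to the Vandermonde determinant, successively in each of its first $l$ variables, and use
$e^{\beta M_\Pi}\le\int q\,|\Pi|^\beta e^{-\beta(g+\zeta)}$. After integration over the other variables we
obtain the required bounds on $\Theta^{(n)}_l$ and on its increments, with the factor
$\int\mathcal R^{(n)}_l(y)\prod q(y_j)\,dy\le\E S^l\le C_l$. $\square$

\medskip
Let us pass to the limit. Below $\nu_*$ is a measure on $[0,\infty)$ with density at most
$A(x^\alpha+x^{-1/2})$, and $\zeta_*$ is a continuous function on $\R$.

\begin{definition}
A simple point process on $\R$, unbounded to the right, is a Gibbs state for $(\nu_*,\zeta_*)$ if the
following holds for all $t>0$ and $K\ge1$. Let $y_1<y_2<\dots$ be its points in $(-t,\infty)$, and let
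$\mathcal Y$ be the configuration with $y_1,\dots,y_K$ removed. Then almost surely the limit
\begin{equation}\label{Phi}
\Phi(x)=\lim_{r\to\infty}\Big(\sum_{y\in\mathcal Y}\chi_r(y)\ell(x,y)-\int\chi_r(y)\ell(x,y)\,\nu_*(dy)\Big)
-\zeta_*(x)
\end{equation}
exists uniformly on $(-t,y_{K+1})$, and the conditional density of $(y_1,\dots,y_K)$ given $\mathcal Y$ is
proportional to
\begin{equation}\label{cond}
\prod_{j<k\le K}(y_k-y_j)^\beta\prod_{j\le K}e^{\beta\Phi(y_j)},\qquad -t<y_1<\dots<y_K<y_{K+1}.
\end{equation}
\end{definition}

\begin{lemma}\label{l:lim}
Let $(\nu_n,\zeta_n)$ be admissible with a fixed $A$, with $R\to\infty$ and $L=o(\sqrt R)$. Suppose that the
densities of $\nu_n$ on $[0,R]$ converge almost everywhere to the density of $\nu_*$, and that
$\zeta_n\to\zeta_*$ locally uniformly. Then the configurations are tight, and every limit point is a Gibbs
state for $(\nu_*,\zeta_*)$.

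If the pairs are confining, a limit point can be written as $x_1<x_2<\dots$. It satisfies the tail bound
(\ref{tail}), and almost surely
\begin{equation}\label{count}
\#\{j:x_j\le x\}=\nu_*[0,x]+O(\log^2x),\qquad x\to\infty .
\end{equation}
Along the same subsequence the first $l$ points in $[-R,\infty)$ converge in law to $(x_1,\dots,x_l)$.
\end{lemma}

\noindent\textbf{Proof.} Tightness follows from $S\le CX$. By the Skorokhod theorem we may assume that, along
a subsequence, the configurations and the variables $X$ converge almost surely. By Lemma \ref{l:cor} the
limit is simple and almost surely has no point at a given $-t$. The bound (\ref{disc}) passes to the limit
without the term containing $L$, so the limit is unbounded to the right.

Subtracting (\ref{farfield}) for two values $r<r'$ gives a bound on the integral of the continuous compactly
supported function $(\chi_{r'}-\chi_r)\ell(z,\cdot)$. This bound passes to the limit, so (\ref{Phi}) exists.
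For finite $n$ the conditional density is given by (\ref{cond}) with
\[
\Phi_n(x)=\sum_{y\in\mathcal Y_n}\ell(x,y)-\int\ell(x,y)\,\nu_n(dy)-\zeta_n(x).
\]
Split $\ell$ into $\chi_r\ell$ and $(1-\chi_r)\ell$. The first part converges for each fixed $r$, since the
densities converge in $L^{3/2}_{loc}$. The second is uniformly small by (\ref{farfield}). Hence
$e^{\Phi_n}\to e^\Phi$ uniformly on compact sets, and the normalized conditional densities converge in $L^1$
almost surely. Testing against bounded continuous functions of $(y_1,\dots,y_K)$ and $\mathcal Y$, we obtain
the Gibbs property. The assertions on confining pairs follow from (\ref{left}), (\ref{disc}) and
$\E e^X\le2e$. $\square$

\medskip
Now set
\[
N_0(x)=\frac{(x_+)^{\alpha+1}}{\pi(\alpha+1)},\qquad\nu_0=dN_0,\qquad
\zeta_0(x)=\frac{\kappa\,(x_-)^{\alpha+1}}{\alpha+1},
\]
where $x_\pm=\max(\pm x,0)$. By a \emph{state of class $s$} we mean a Gibbs state for $(\nu_0,\zeta_0)$ of the
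form $x_1<x_2<\dots$ such that almost surely
\[
\#\{j:x_j\le x\}=N_0(x)+s\sqrt x+o(\sqrt x),\qquad x\to\infty .
\]
Let $\mathcal F$ be the family of functions $F=f_1(x_1)\cdots f_l(x_l)$, where $l\ge1$ and the $f_j\ge0$ are
smooth and nondecreasing with compactly supported derivatives. The expectations of these functions determine
the law of $(x_j)$.

\begin{lemma}\label{l:mon}
If $(x_j)$ and $(\tilde x_j)$ are states of classes $s>\tilde s$, then $\E F(x)\le\E F(\tilde x)$ for all
$F\in\mathcal F$.
\end{lemma}

\noindent\textbf{Proof.} We use the Holley--Preston inequality \cite{Pr,KR}: if two probability densities on
$\R^K$ satisfy
\begin{equation}\label{HP}
f(y\wedge\tilde y)\,\tilde f(y\vee\tilde y)\ge f(y)\,\tilde f(\tilde y)\quad\hbox{for all }y,\tilde y,
\end{equation}
with coordinatewise minimum and maximum, then $\int Ff\le\int F\tilde f$ for all bounded nondecreasing $F$.

Take the two states independent, and let $K\ge l$. Let $\Omega$ be the event that $x_1,\tilde x_1>-t$ and
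$x_j\le\tilde x_j$ for all $j>K$. It is determined by $\mathcal Y$ and $\tilde{\mathcal Y}$. Since
$s>\tilde s$, its probability tends to $1$ as $t,K\to\infty$. On $\Omega$ the function
\[
h(y)=\#\{j>K:x_j\le y\}-\#\{j>K:\tilde x_j\le y\}
\]
is nonnegative, vanishes for $y<x_{K+1}$, and is $O(\sqrt y)$ at infinity. Integration by parts in
(\ref{Phi}) gives
\[
\tilde\Phi(x)-\Phi(x)=\int h(y)\Big(\frac1{y-x}-\frac y{1+y^2}\Big)dy,\qquad -t<x<x_{K+1},
\]
which is nondecreasing in $x$.

Let us verify (\ref{HP}) for the two conditional densities (\ref{cond}). If $y$ and $\tilde y$ lie in their
respective domains, then so do $y\wedge\tilde y$ and $y\vee\tilde y$, because $x_{K+1}\le\tilde x_{K+1}$. The
one-particle factors satisfy the inequality because $\tilde\Phi-\Phi$ is nondecreasing. For $j<k$, the numbers
$y_k\wedge\tilde y_k-y_j\wedge\tilde y_j$ and $y_k\vee\tilde y_k-y_j\vee\tilde y_j$ lie between $y_k-y_j$ and
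$\tilde y_k-\tilde y_j$ and have the same sum, so their product is at least as large. Thus
$\E\{(F(x)-F(\tilde x))\mathbf 1_\Omega\}\le0$, and it remains to let $t,K\to\infty$. $\square$

\begin{lemma}\label{l:uniq}
There is exactly one state of class $0$. It satisfies (\ref{tail}), and (\ref{count}) with $\nu_*=\nu_0$.
\end{lemma}

\noindent\textbf{Proof.} We construct states of all small classes $s$ and show that they are close to each
other. Fix a smooth function $\theta_*$ which vanishes for $x\le1$ and equals $\sqrt x$ for $x\ge2$, and put
\[
b(x)=\int\ell(x,y)\,\theta_*'(y)\,dy .
\]
This function is smooth. We have $\int_0^\infty\log|1-x/y|\,d\sqrt y=\pi\sqrt{x_-}$, and the measure
$d\theta_*-d\sqrt{y_+}$ has zero mass and compact support. So $b(x)-\pi\sqrt{x_-}$ is analytic at infinity. In
particular, $|b|\le C\br x^{1/2}$ and $|b'|\le C$ on $\R$, while for $x\ge0$ we have $|b|\le C$ and
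$|b'|+|b''|\le C\br x^{-2}$.

Given a large $n$, define $R$ by $N_0(R)=n$, and put $\theta=\theta_*\chi_{R/4}$. Let $\nu^s$ have the density
$\rho_s=x^\alpha/\pi+s\theta'$ on $[0,R]$, and let $g^s$ be its potential. Let $\zeta^s=\zeta_0-sb$ on $[-R,R]$
and $\zeta^s=+\infty$ elsewhere. If $|s|\le s_0$ with $s_0$ small, then $\rho_s$ is comparable to $x^\alpha$.
The pairs $(\nu^s,\zeta^s)$ are then admissible and confining, with a fixed $A$ and $L=(\alpha+1)\log R$. By
Lemma \ref{l:lim}, their limit points are Gibbs states for $(\nu_0+s\,d\theta_*,\ \zeta_0-sb)$. The two terms
with $s$ cancel in (\ref{Phi}). So, by (\ref{count}), these limit points are states of class $s$. The case
$s=0$ proves existence and the two bounds.

Let $\E_s$ be the expectation for the pair $(\nu^s,\zeta^s)$, with the points labeled in increasing order. We
claim that
\begin{equation}\label{Lip}
\Big|\frac d{ds}\E_sF\Big|\le C_F,\qquad F\in\mathcal F,\quad|s|\le s_0,
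\end{equation}
uniformly in $n$. Direct differentiation gives
\begin{equation}\label{ds}
\frac d{ds}\E_sF=-\beta\,\mathbf{Cov}_s\Big(F,\sum_j(\dot g-b)(x_j)\Big),\qquad
\dot g(x)=\partial_sg^s(x)=\hbox{p.v.}\!\int\frac{\theta(y)\,dy}{x-y}.
\end{equation}
Put $\psi=-\theta/\rho_s$, a smooth function supported in $[1,R/2]$, and
$\Psi(x,y)=(\psi(x)-\psi(y))/(x-y)$. For small $\delta$ the change of variables
$x_j\mapsto x_j+\delta\psi(x_j)$ preserves the order of the points. Differentiating in $\delta$, we get
$\E_sJ=0$ and $\E_s\{FJ\}=-\E_s\sum_j\psi(x_j)\partial_jF$, where
\[
J=\sum_j\psi'(x_j)+\beta\sum_{j<k}\Psi(x_j,x_k)-\beta\sum_j\psi(x_j)\,(g^s+\zeta^s)'(x_j).
\]
By the choice of $\psi$ we have $\int\Psi(x,y)\,\nu^s(dy)=\psi(x)(g^s)'(x)+\dot g(x)$ and
$\psi\,(\zeta^s)'=-s\psi b'$. Substituting $\sum\delta_{x_j}=\nu^s+\xi$ in the double sum, we find
$J=\beta\sum_j(\dot g-b)(x_j)+H+\const$ with
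\[
H=\frac\beta2\iint\Psi\,d\xi\,d\xi+\int\Big(\big(1-\tfrac\beta2\big)\psi'+\beta s\psi b'+\beta b\Big)d\xi .
\]
Therefore (\ref{ds}) becomes
\begin{equation}\label{ds2}
\frac d{ds}\E_sF=\E_s\sum_{j\le l}\psi(x_j)\partial_jF+\mathbf{Cov}_s(F,H).
\end{equation}
We have $|\psi^{(k)}(x)|\le C\br x^{1/2-k}$ for $k\le3$, so the first term is bounded. Further, for
$|x|\le|y|$,
\[
|\partial_x\partial_y\Psi(x,y)|\le C\br x^{-1/2}\br y^{-2}\le C\br x^{-5/4}\br y^{-5/4}.
\]
For $|x-y|\le\br y/2$ this follows from the bound on $\psi'''$, and otherwise from the formula
\[
\partial_x\partial_y\Psi=\frac{\psi'(x)+\psi'(y)}{(x-y)^2}-2\,\frac{\psi(x)-\psi(y)}{(x-y)^3}.
\]
Let $h(x)=\xi(-\infty,x]$. Here $L\sqrt{r/R}\le C\log r$ for $2\le r\le R$. So (\ref{disc}) and (\ref{left})
show that $h$ vanishes outside $[-CX,R]$ and that $|h(x)|\le CX^2\log^2\br x$. Integrating by parts in each
variable, we obtain $|H|\le CX^4$. Thus (\ref{ds2}) implies (\ref{Lip}).

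Fix $0<s\le s_0$, and take limit points $x^+$ and $x^-$ of the models with parameters $s$ and $-s$ along a
common subsequence. By Lemma \ref{l:mon} and (\ref{Lip}), every state $x$ of class $0$ satisfies
\[
\E F(x^+)\le\E F(x)\le\E F(x^-)\le\E F(x^+)+2C_Fs .
\]
So the values of $\E F$ for two states of class $0$ differ by at most $2C_Fs$. Since $s$ is arbitrary, the two
states coincide. $\square$

\medskip
We define $\PP_{\beta,\alpha,\kappa}$ to be the state of class $0$, and return to the pairs $(\nu_n,\zeta_n)$
which come from $V$. By \textbf{C1} the densities of $\nu_n$ converge to that of $\nu_0$.

Assume \textbf{C3}. Then the pairs are confining and $\zeta_n\to\zeta_0$ locally uniformly. By Lemma
\ref{l:lim} every limit point is a state of class $0$, so the configurations converge to
$\PP_{\beta,\alpha,\kappa}$. By Lemma \ref{l:cor} the functions $\mathcal R^{(n)}_l$ are precompact for locally
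uniform convergence. All moments of $S$ are bounded, so each of their limits is the $l$th correlation function
of $\PP_{\beta,\alpha,\kappa}$. This proves the sufficiency in (i). The same argument, applied to the model
with $s=0$, shows that $\mathcal R_l$ exists and is continuous for all $\beta,\alpha,\kappa$.

Conversely, assume \textbf{C1}, \textbf{C2}, and that $\mathcal R^{(n)}_l\to\mathcal R_l$ locally uniformly for
all $l$. The density of $y_1$ under (\ref{cond}) is locally bounded below on $(-t,y_{K+1})$, and $t,K$ are
arbitrary. Hence $\mathcal R_1>0$ everywhere. Since
$1\le e^{\beta\zeta_n}=\Theta^{(n)}_1/\mathcal R^{(n)}_1$, Lemma \ref{l:cor} shows that the sequence $\zeta_n$
is precompact for locally uniform convergence. Let $\zeta_*$ be one of its limits. By Lemma \ref{l:lim}, along a
further subsequence the configurations converge to a Gibbs state for $(\nu_0,\zeta_*)$. This state has the
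correlation functions $\mathcal R_l$. They determine the law, because by (\ref{main}) the number of points in a
bounded set has an exponential moment. So $\PP_{\beta,\alpha,\kappa}$ is a Gibbs state for both
$(\nu_0,\zeta_*)$ and $(\nu_0,\zeta_0)$. Comparing the two forms of (\ref{cond}), we see that $\zeta_*-\zeta_0$
is constant. Both functions vanish for $x\ge0$, so $\zeta_*=\zeta_0$. Thus $\zeta_n\to\zeta_0$ uniformly on
$[-2,-1]$. This is \textbf{C3}, because the intervals $[1/a_n,2/a_n]$ cover all small $t>0$. Assertion (i) is
proved.

Under \textbf{C4} we have $\nu_n(-\infty,0)=0$. Together with (\ref{growth}) it also gives
\[
\zeta_n(x)\ge c_Vn\log(2+|x|/R),\qquad x\le-R,
\]
with $c_V>0$. In this region $\Lambda(x+i)\le CL\log(2+|x|/R)$, and $L=o(n)$. By (\ref{out}), a point
$x_j\le-R$ forces $X$ to be at least of order $n$, and the probability of this tends to zero. So the last part
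of Lemma \ref{l:lim} gives the convergence of the largest eigenvalues. The law of $x_1$ has no atoms, so the
gap probabilities converge as well. The same bounds and the confining property show that the right side of
(\ref{corb}) tends to zero as $\min y_j\to-\infty$ with $\max y_j\le s$, uniformly in large $n$. This proves
(ii).

The bound (\ref{tail}) is contained in Lemma \ref{l:uniq}. Finally, $V=\lambda^2/2$ satisfies \textbf{C1--C4}
with $\lambda_0=2$, $\alpha=1/2$ and $\gamma=\kappa=1$. Comparing (ii) with the result of \cite{RRV} quoted in
Section \ref{sec:1}, we obtain (iii). $\square$

\section{Proofs of Theorems \ref{t:2} and \ref{t:3}}\label{sec:3}

\noindent\textbf{Proof of Theorem \ref{t:2}.} By Theorem \ref{t:1} it is enough to show that (\ref{peano}) is
equivalent to \textbf{C3} with $\kappa=1$. Let $f(w)$ be $\log|1+w|$ minus its Taylor polynomial of degree
$2k+1$ at zero. For a small fixed $d_1$, the part of $\N$ outside $[\lambda_0-d_1,\lambda_0]$ has a potential
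analytic at $\lambda_0$. Moreover, $y^{-2k-1}\rho(\lambda_0-y)$ is integrable at $y=0$. Hence, for some
polynomial $p_0$,
\[
G(\lambda_0+t)=p_0(t)+\int_0^{d_1}f(t/y)\,\rho(\lambda_0-y)\,dy+O(t^{2k+2}).
\]
Integration by parts gives
\[
\int_0^\infty f(\pm1/v)\,v^\alpha dv=-\frac1{\alpha+1}\,\hbox{p.v.}\!\int_0^\infty\frac{dv}{\sqrt v\,(v\pm1)},
\]
which equals $-\pi/(\alpha+1)$ for the upper sign and $0$ for the lower one. The integral on the left converges
absolutely. Substituting $y=|t|v$ and using (\ref{rho}), dominated convergence and (\ref{W}), we get
\[
\frac12V(\lambda_0+t)=\const+p_0(t)+\Big(W(\lambda_0+t)-\frac{(\gamma t_+)^{\alpha+1}}{\alpha+1}\Big)
+o(|t|^{\alpha+1}).
\]
The expression in brackets vanishes for small $t<0$. A polynomial which is $o(|t|^{\alpha+1})$ from the left is
so from both sides. Therefore (\ref{peano}) holds exactly when this expression is $o(t^{\alpha+1})$ as
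$t\downarrow0$. $\square$

\medskip
\noindent\textbf{Proof of Theorem \ref{t:3}.} Let $\mathcal C\subset[-5,-4]$ be the middle-third Cantor set and
$\mu_c$ its standard probability measure. Put
\[
\N=\tfrac12\mu_c+c_\alpha(4-\lambda^2)_+^\alpha\,d\lambda,
\]
with $c_\alpha$ chosen so that the mass is $1$. Then $\N(I)\le C|I|^{1/2}$ for all intervals, so $G$ is H\"older
continuous. Condition \textbf{C1} holds at $\lambda_0=2$ with some $\gamma$. Define
\[
W(\lambda)=\begin{cases}\kappa\,\big(\gamma\dist(\lambda,[-2,2])\big)^{\alpha+1}/(\alpha+1),&\lambda\ge-3,\\
D\,|\log\dist(\lambda,\mathcal C)|^{-2\alpha-1},&\dist(\lambda,\mathcal C)\le1/2 .\end{cases}
\]
On the two remaining intervals extend $W$ continuously as a positive Lipschitz function which grows linearly at
$-\infty$. By (\ref{W}), the potential $V=2(G+W)$ has the equilibrium measure $\N$. It satisfies
(\ref{growth}), \textbf{C3} and \textbf{C4}, and its local modulus of continuity is at most
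$3D|\log\delta|^{-2\alpha-1}$ for small $\delta$. By (\ref{Lchoice}) we can fix $D>0$ so small that the scaled
pairs are admissible with $L=\varepsilon_0\sqrt R$. From now on constants may depend on $V$.

We improve the lower bound (\ref{Lagr}) by choosing another polynomial $Q$. Let $\hat\mu_c$ be the balayage of
$\mu_c$ onto $[-2,2]$, and let
\[
\mathcal G(z)=\int\log|z-\mu|\,(\hat\mu_c-\mu_c)(d\mu)+\const
\]
be the Green potential of $\mu_c$ in the complement of $[-2,2]$. The explicit Green function of an interval
shows that $\hat\mu_c$ has a density at most $C(4-\lambda^2)^{-1/2}$, and that
\[
0\le\mathcal G(\lambda)\le C\min\{1,\dist(\lambda,[-2,2])^{1/2}\},\qquad
\mathcal G(2-it)\ge c\sqrt t\quad(0<t<1).
\]
Put $m=c_1\sqrt R$ with a small $c_1>0$, and $v(z)=m\,\mathcal G(2-z/a_n)$. The image of the positive measure
$n\N+m(\hat\mu_c-\mu_c)$ under (\ref{scale}) has the potential $g+v+\const$. It satisfies \textbf{A1--A3} with
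a larger $A$ and with $L=C\log R$. So Lemma \ref{l:Q} gives a polynomial $Q$ of degree less than $n$ with
\[
\log|Q(x)|\le(g+v)(x)-B\log\br x,\qquad\log|Q(iy)|\ge g(iy)+c\sqrt y-C\log y
\]
for $x\in\R$ and $2\le y\le R$.

Let $\mathcal C_n$ be the image under (\ref{scale}) of the $e^{-\sqrt R}$-neighborhood of $\mathcal C$. Its
Lebesgue measure is at most $e^{-c\sqrt R}$. Let $\phi$ be the uniform density on $\mathcal C_n$. If $c_1$ is
small enough, then for every $j$
\begin{equation}\label{Uj2}
e^{(v-\zeta)(x_j)-U_j}\le Ce^{-M}\big(S(T+T_\phi)\big)^{1/\beta}\br{x_j}^{1+2/\beta}.
\end{equation}
For $x_j\in\mathcal C_n$ this follows from the definition (\ref{swap}) of $T_\phi$, since $\zeta\ge0$ and
$v\le Cc_1\sqrt R$. For the other points it follows from (\ref{Uj}), because $v\le\zeta+C$ outside
$\mathcal C_n$. Indeed, for $\lambda\ge-3$ the last inequality compares a square root with the power
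$\alpha+1$. For $\lambda<-3$ outside the neighborhood we have $nW\ge DnR^{-\alpha-1/2}\ge c\sqrt R$.

Repeat (\ref{Lagr}) with the new $Q$ and with (\ref{Uj2}), and use the bound $u(i)\le M+C$ of Lemma
\ref{l:up}. This gives
\begin{equation}\label{contra}
\int\ell(iy,x)\,\xi(dx)=u(iy)-u(i)\ge c\sqrt y-C\log y-Y_n,\qquad2\le y\le R,
\end{equation}
where $Y_n=C\log(S(1+T+T_\phi))$. These variables do not depend on $y$, and they are tight by (\ref{main}) and
(\ref{swap}).

Suppose that a subsequence of the configurations converges to $\PP_{\beta,\alpha,\kappa}$. By
(\ref{farfield}), for each fixed $y$ the left side of (\ref{contra}) converges in law to
\[
-\int\big(\#\{j:x_j\le x\}-N_0(x)\big)\Big(\frac x{x^2+y^2}-\frac x{x^2+1}\Big)dx .
\]
By (\ref{count}) this is almost surely $O(\log^3y)$ as $y\to\infty$, which contradicts (\ref{contra}) for
large $y$. $\square$

\end{document}
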